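\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\OSp}{OSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

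\begin{document}

\title[Syzygies for the Brauer algebra]{Syzygies for the Brauer algebra, the ortho-symplectic supergroup and determinantal thickenings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all higher relations in the Schur-Weyl duality between the Brauer algebra and the supergroup $\OSp(m|2n)$. They are obtained from a Hochster type formula for the syzygies of an arbitrary invariant ideal in the coordinate ring of symmetric, skew-symmetric or generic matrices.
\end{abstract}

\maketitle

\section{Introduction}

This paper computes the syzygies among Brauer diagrams acting on tensor space. Let $V$ be a complex superspace of superdimension $m|2n$ with a non-degenerate supersymmetric form, and put $G=\OSp(V)$ and $\delta=m-2n$. Ehrig and Stroppel \cite{ES} showed that for small $d$ the Brauer algebra $\Br_d(\delta)$ is the centralizer of $\mathfrak{osp}(V)$ on $V^{\otimes d}$, and they pointed to the kernel of the action as the next object to describe. The map
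\begin{equation}\label{SW}
\Br_d(\delta)\longrightarrow \End_G(V^{\otimes d})
\end{equation}
is now known to be surjective for all $d$, see \cite{Sergeev}, \cite{LZ1}, \cite{DLZ}, and its kernel is known as well, see \cite{LZ2}, \cite{Zhang}, \cite{Coul}.

These two fundamental theorems are the beginning of a resolution. For a vector space $U$, the maps \eqref{SW} are the multilinear parts of a surjection of algebras
\[
R=\Sym(S^2U)\longrightarrow A=\Sym(V\otimes U)^G ,
\]
and the higher relations are the groups $\Tor_i^R(A,\mC)$. We describe them by their characters as polynomial functors of $U$. For $a,b\geq1$ set
\[
L_{a,b}(w)=\sum_{\alpha}w^{|\alpha|}\,s_{(a^b+\alpha,\ \alpha')},
\]
where $\alpha$ runs through the partitions with at most $\min(a,b)$ rows. The index of the Schur function is the rectangle with $b$ rows of length $a$, with $\alpha$ attached on its right and the transpose $\alpha'$ attached below.

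\begin{thmA}\label{thmA}
Let $e=\min(\lfloor m/2\rfloor,n)$ be the defect of $G$. Put $\varepsilon=1$ if $m$ is even and $m\leq 2n$, and $\varepsilon=0$ otherwise. Then
\begin{multline*}
\sum_{i\geq 0}w^i\ch\Tor^R_i(A,\mC)=1+\sum_{q\geq0}w^{(q+1)(2q+1)}\genfrac{[}{]}{0pt}{}{q+e}{q}_{w^4}\\
\times\Big(L_{2n+2q+2,\,m+2q+1}(w)+\varepsilon\,w^{m+2q+2}L_{2n+2q+3,\,m+2q+2}(w)\Big).
\end{multline*}
\end{thmA}

The brackets denote a Gaussian binomial coefficient. The coefficient of $w$ is the rectangle $((2n+2)^{m+1})$, which accounts for the injectivity of \eqref{SW} exactly in the range $d<(m+1)(n+1)$. For $n=0$ or $m=0$ we recover the resolutions of J\'ozefiak, Pragacz and Weyman \cite{JPW} for symmetric minors and for Pfaffians.

The kernel of $R\to A$ is only one of the $\GL(U)$-invariant ideals of $R$, and our main result treats all of them. It also covers the two other spaces of matrices. So let $R$ be one of
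\[
\Sym(S^2U),\qquad \Sym(\Lambda^2U),\qquad \Sym(U\otimes U').
\]
In each case the irreducible constituents $R_\mu$ of $R$ are labelled by partitions. The invariant ideals are the sums $I=\bigoplus_{\mu\in\cI}R_\mu$, where $\cI$ is closed under adding boxes. The $k$th linear strand of the minimal free resolution of $R/I$ is generated by
\[
T_k(I)=\bigoplus_{i\geq0}\Tor^R_i(R/I,\mC)_{i+k},
\]
and the summands are separated by their degrees.

A \emph{cube} is an interval $Q=[\mu^-,\mu^+]$ of partitions such that each box of $\mu^+/\mu^-$ can be removed from $\mu^+$. It defines a simplicial complex
\[
\Delta_I(Q)=\{F\subseteq\mu^+/\mu^-\mid \mu^-\cup F\notin\cI\}.
\]
In Section \ref{sec:arcs} we read off from the arc diagram of a partition $\nu$ a finite set $\cQ(\nu)$ of cubes, and we define a character $\ell_\nu$ by a unitriangular system of equations. Neither depends on $I$.

\begin{thmA}\label{thmB}
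For every invariant ideal $I\subseteq R$ and every $k\geq0$,
\[
\ch T_k(I)=\sum_\nu\ \sum_{Q=[\mu^-,\mu^+]\in\cQ(\nu)}\dim\widetilde H^{\,k-|\mu^-|-1}\big(\Delta_I(Q),\mC\big)\;\ell_\nu .
\]
\end{thmA}

Here the empty complex has no cohomology, and $\{\emptyset\}$ has $\widetilde H^{-1}=\mC$. Only finitely many $\nu$ contribute in each degree. The $\ell_\nu$ are characters of simple modules over a Lie superalgebra, so the sum is free of cancellation. Every simplicial complex occurs as some $\Delta_I(Q)$, but for the most classical ideals the cohomology is given by a count.

\begin{corA}\label{corC}
Let $I$ be a power, a symbolic power or a product of determinantal ideals of a symmetric or generic matrix. For $\nu\neq\emptyset$ and $Q\in\cQ(\nu)$ let $z_Q$ be the topmost box of $\mu^+/\mu^-$. Then the coefficient of $\ell_\nu$ in $\ch T_k(I)$ is the number of pairs $(Q,\mu)$ with
\[
\mu\in Q\in\cQ(\nu),\qquad |\mu|=k,\qquad \mu\notin\cI,\qquad \mu\cup\{z_Q\}\in\cI .
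\]
The same holds for Pfaffian ideals if $z_Q$ is the bottommost box.
\end{corA}

The invariant ideals were classified in 1980, see \cite{DEP}, \cite{Ab}, \cite{AD}. Resolutions were found for the reduced ones \cite{Lascoux}, \cite{JPW} and for some further families, such as powers of the ideal of maximal minors \cite{ABW}. For generic matrices, Raicu and Weyman resolved the ideals generated by one rectangle \cite{RW1}, and Theorem \ref{thmA} is the ortho-symplectic counterpart of their formula. They conjectured the answer for the ideal generated by any single $R_\mu$ \cite{RW2}, and Huang proved it \cite{Huang}. To our knowledge there was no formula for arbitrary invariant ideals, or for arbitrary powers of determinantal ideals, in any of the three cases. The shape of Theorem \ref{thmB} is that of Hochster's formula for monomial ideals \cite{Hochster}; compare also \cite{MR}.

The proof uses an action of a Lie superalgebra on the Koszul complex. Such actions on syzygies go back to \cite{PW} and \cite{AW}. Sam \cite{Sam} found that the periplectic Lie superalgebra is the one which belongs to symmetric and skew-symmetric matrices, and the description of the Koszul complex by Kac modules is the starting point of \cite{RW2}. Our contribution is to determine the differential. Using the translation functors of \cite{BDEA}, we construct exact functors which turn the Koszul complex into a direct sum of cubes of one-dimensional spaces. We then show that every edge of every cube is an isomorphism. An ideal cuts a simplicial cochain complex out of each cube, and this gives Theorem \ref{thmB}.

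\section{The Brauer algebra and invariant ideals}\label{sec:ideals}

The ground field is $\mC$. We write $\bS_\la$ for the Schur functor with character $s_\la$, and $2\mu$ for the partition $(2\mu_1,2\mu_2,\dots)$. Partitions of this form are called \emph{even}. We will use the following classical result of \cite{Ab}, \cite{AD} and \cite{DEP}.

\begin{theorem}\label{thm:ideals}
The algebras $\Sym(S^2U)$, $\Sym(\Lambda^2U)$ and $\Sym(U\otimes U')$ are the direct sums over all $\mu$ of
\[
R_\mu=\bS_{2\mu}U,\qquad R_\mu=\bS_{(2\mu)'}U,\qquad R_\mu=\bS_\mu U\otimes\bS_\mu U'
\]
respectively. In each case $R_\mu$ has degree $|\mu|$, and it generates the ideal $\bigoplus_{\kappa\supseteq\mu}R_\kappa$.
\end{theorem}

Let $R=\Sym(S^2U)$. For $U=\mC^{2d}$, the weight space of weight $(1,\dots,1)$ in $R$ has the Brauer diagrams on $2d$ vertices as a basis. The same weight space of $A$ is $(V^{\otimes 2d})^G\cong\End_G(V^{\otimes d})$, and the map $R\to A$ given by the form restricts to \eqref{SW}. The two fundamental theorems read as follows, see \cite{LZ1}, \cite{LZ2}, \cite{Zhang}.

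\begin{theorem}\label{thm:SFT}
The map $R\to A$ is surjective. Its kernel is the sum of those $R_\mu$ for which $\mu$ contains the box in row $m+1$ and column $n+1$.
\end{theorem}

Now let $R$ be any of the three algebras, with linear part $R_1$. The Koszul complex $(R/I)\otimes\Lambda(R_1)$ computes $\Tor^R(R/I,\mC)$. We grade it by the degree of the first factor:
\begin{equation}\label{Koszul}
C^k(I)=\bigoplus_{|\mu|=k,\ \mu\notin\cI}R_\mu\otimes\Lambda(R_1),\qquad H^k(C(I))=T_k(I).
\end{equation}
The differential is a sum of components
\[
\varphi_{\mu,\kappa}\colon R_\mu\otimes\Lambda(R_1)\to R_\kappa\otimes\Lambda(R_1),
\]
where $\kappa$ is $\mu$ with one box added. By Theorem \ref{thm:ideals}, the image of $\varphi_{\mu,\kappa}$ contains $R_\kappa\otimes1$.

\begin{remark}\label{rem:skew}
The complex \eqref{Koszul} is a complex of polynomial functors, and these form a semisimple category. So its cohomology is determined by evaluation on spaces of large dimension, and it commutes with evaluation on any superspace. Evaluating the symmetric case on a purely odd space gives the skew-symmetric case, with all Schur functors transposed. We therefore need not mention the skew-symmetric case again.
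\end{remark}

\section{Arc diagrams and cubes}\label{sec:arcs}

The \emph{diagram} of a partition $\nu$ has the symbol $\bullet$ at the vertices $\nu_i-i\in\mZ$ for $i\geq1$, and the symbol $\circ$ at all other vertices. So $\nu_i$ is the number of $\circ$'s to the left of the $i$th $\bullet$ from the right.

Read each $\circ$ as an opening bracket and each $\bullet$ as a closing bracket, and join matching brackets by \emph{arcs}. There are finitely many arcs. The remaining symbols are called \emph{free}, and all free $\bullet$'s lie to the left of all free $\circ$'s. An arc $c$ has a left end $l(c)$ and a right end $r(c)$. Its \emph{size} $|c|$ is the number of arcs under $c$, including $c$, and we call $c$ even or odd accordingly.

Arcs of size one are called \emph{leaves}. They correspond to the removable boxes of $\nu$: for a leaf $(p,p+1)$, moving the $\bullet$ from $p+1$ to $p$ removes a box of content $p+1$.

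\begin{definition}
The \emph{parent} of an arc $c$ is the left end of the smallest arc enclosing $c$. If there is no such arc, it is the nearest free $\circ$ to the left of $c$. If this does not exist either, $c$ is an \emph{orphan}.

A \emph{selection} is a set $S$ of arcs which contains no orphans and no two arcs with the same parent. Let $\nu[S]$ be obtained from $\nu$ by moving, for each $c\in S$, the $\bullet$ at $r(c)$ to the parent of $c$. We denote the set of all $\nu[S]$ by $D(\nu)$.
\end{definition}

The children of a $\circ$ form an uninterrupted row of arcs immediately to its right. The partition $\nu[S]$ determines $S$, and it is contained in $\nu$. These moves are a reformulation of the arrow diagrams of \cite{BDEA}.

\begin{lemma}\label{lem:recursion}
Let $(p,p+1)$ be a leaf of $\nu$, and let $\nu^-$ be $\nu$ with the corresponding box removed. Take all $\kappa\in D(\nu^-)$ with $\bullet$ at $p$, and move this $\bullet$ to an adjacent vertex carrying $\circ$ in all possible ways. The result is the set $D(\nu)$, with each element obtained once.
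\end{lemma}

\begin{proof}
Call the leaf $c$. Suppose first that it has a parent $x$, with children $a_1,\dots,a_k,c,b_1,\dots,b_j$ from left to right. In $\nu^-$ there is a new arc $a=(x,p)$, and the children of $x$ are the $a_i$. The $\circ$ at $p+1$ has the children $b_i$. It is free if $x$ was free, and otherwise it is joined to the former partner of $x$.

An element $\kappa$ has $\bullet$ at $p$ exactly if $a$ is not selected. Such a $\kappa$ is given by a choice at $x$, a choice at $p+1$, and choices at the other $\circ$'s which are the same as for $\nu$. The $\bullet$ at $p$ can move to the right exactly if no $b_i$ is selected. This produces the elements of $D(\nu)$ in which the choice at $x$ is nothing or one of the $a_i$. It can move to the left exactly if $k=0$ or $a_k$ is selected. This produces the elements in which the choice at $x$ is $c$ or one of the $b_i$.

Now suppose that $c$ is an orphan. In $\nu^-$ the $\bullet$ at $p$ is free, and every $\kappa$ has $\bullet$ at $p-1$. The $\circ$ at $p+1$ is free or is the left end of an orphan. Its children are the orphans of $\nu$ which directly follow $c$. The $\bullet$ at $p$ can only move to the right, and it can do so exactly if none of these children is selected. This again produces $D(\nu)$.
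\end{proof}

We next determine the even partitions in $D(\nu)$.

\begin{definition}
A partition $\nu$ is \emph{admissible} if
\begin{enumerate}[({A}1)]
\item all orphans are even,
\item every $\circ$ has at most one odd child, and
\item every free $\circ$ with an odd child has an even number of $\circ$'s to its left.
\end{enumerate}
For admissible $\nu$ let $\nu^{\rm top}=\nu[S_0]$, where $S_0$ consists of the following even arcs:
\begin{itemize}
\item each arc which is directly followed by an odd arc with the same parent;
\item the last child of each free $\circ$ which has children, none of them odd, and has an even number of $\circ$'s to its left.
\end{itemize}
To \emph{flip} an odd arc $c$ means to move a $\bullet$ from $r(c)$ to $l(c)-1$ and, if $c$ is not a leaf, also a $\bullet$ from $r(c)-1$ to $l(c)$.
\end{definition}

\begin{proposition}\label{prop:cubes}
The set $D(\nu)$ contains an even partition if and only if $\nu$ is admissible. In that case the sets $\{l(c)-1,\,l(c),\,r(c)-1,\,r(c)\}$ for the odd arcs $c$ are pairwise disjoint. The even partitions in $D(\nu)$ are exactly those obtained from $\nu^{\rm top}$ by flipping an arbitrary set of odd arcs.
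\end{proposition}

\begin{proof}
Let $\la=\nu[S]$. It is even if and only if each of its $\bullet$'s has an even number of $\circ$'s to its left. On the interval $[l(c),r(c)]$ the diagram of $\la$ has $|c|$ symbols $\circ$ if $c\notin S$, and $|c|+1$ if $c\in S$. Orphans are never selected, and they are preceded only by orphans and free $\bullet$'s. So the condition at the free $\bullet$'s and at the right ends of the orphans is (A1).

Every other $\bullet$ of $\la$ lies at a parent $x$ or at the right end of a child of $x$. Let $c_1,\dots,c_k$ be the children of $x$ from left to right, and put $\sigma_i=|c_1|+\dots+|c_i|$. Let $o(x)$ be the number of $\circ$'s of $\la$ to the left of $x$. Modulo $2$, the conditions at $x$ and at the $r(c_i)$ are
\[
\begin{array}{ll}
\text{if no child is selected:}&\sigma_i\equiv o(x)+1\text{ for all }i,\\[2pt]
\text{if $c_j$ is selected:}&o(x)\equiv0,\quad\sigma_i\equiv0\text{ for }i<j,\quad\sigma_i\equiv1\text{ for }i>j.
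\end{array}
\]
They force (A2), and they have the following solutions.
\begin{enumerate}[(a)]
\item If $c_j$ is odd, then $o(x)$ is even and the selected child is $c_j$ or $c_{j-1}$. For $j=1$ the second option means that nothing is selected.
\item If no child is odd, then either $o(x)$ is odd and nothing is selected, or $o(x)$ is even and $c_k$ is selected.
\end{enumerate}
If $x$ is free, no $\bullet$ moves across $x$, so $o(x)$ can be computed in $\nu$. This gives (A3).

Now let $x=l(c)$, and assume that the conditions hold at the parent of $c$, or that $c$ is an even orphan. Then $o(x)$ is odd exactly if $c$ is odd and not selected. By (A2) an even arc has exactly one odd child, and an odd arc has none. So for even $c$ we are in case (a), and $o(x)$ is even as required. For odd $c$ we are in case (b), and the last child of $c$ is selected exactly if $c$ is.

Working from the outside inwards, we see that (A1)--(A3) are sufficient, that each odd arc may be selected or not, and that the rest of $S$ is then forced. Selecting no odd arc gives $S_0$. By (a) and (b), selecting an odd arc has the effect of flipping it.

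It remains to check disjointness. For an odd arc $c$, the vertex $l(c)-1$ is either the parent of $c$, which is not the left end of an odd arc, or the right end of an even arc which is not a last child. If $c$ is not a leaf, then $r(c)-1$ is the right end of an even last child. In each case the vertex determines $c$.
\end{proof}

Flipping a leaf moves one $\bullet$ two steps to the left over a $\circ$. So it removes one box from $\mu$ if the partition is $2\mu$. Flipping a larger odd arc changes the symbols at four vertices.

\begin{definition}\label{def:sym}
Let $R=\Sym(S^2U)$. If $\nu$ is not admissible, put $\cQ(\nu)=\emptyset$. Otherwise $\cQ(\nu)$ contains one cube $[\mu^-,\mu^+]$ for each set $B$ of odd arcs which are not leaves. Here $2\mu^+$ is obtained from $\nu^{\rm top}$ by flipping $B$, and $2\mu^-$ is obtained by flipping all leaves as well. The characters $\ell_\nu$ are defined by
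\begin{equation}\label{ell}
s_\la P=\sum_{\nu:\ \la\in D(\nu)}\ell_\nu,\qquad\text{where}\quad P=\prod_{i\leq j}(1+x_ix_j).
\end{equation}
\end{definition}

The system \eqref{ell} is unitriangular. Its solution $\ell_\nu$ is $s_\nu$ plus a possibly infinite combination of Schur functions $s_\kappa$ with $\kappa\supsetneq\nu$. By Proposition \ref{prop:cubes} we have:
\begin{equation}\label{adjacent}
\parbox{0.85\textwidth}{\it The set $\{\mu\mid 2\mu\in D(\nu)\}$ is the disjoint union of the cubes in $\cQ(\nu)$, and two of its elements which differ by one box lie in the same cube.}
\end{equation}

\begin{example}
For $\nu=(4,2)$ the relevant part of the diagram is $\circ\circ\bullet\circ\circ\,\bullet$. Its only arcs are two leaves, and the only cube is $[(1),(2,1)]$. For $\nu=(4,4,4)$ the diagram is $\circ\circ\circ\circ\bullet\bullet\bullet$, with nested arcs of sizes $1,2,3$. The cubes are $[(2,2,1),(2,2,2)]$ and $[\emptyset,(1)]$. For $\nu=(3,3)$ we have $\nu^{\rm top}=(2)$, and the only cube is $[\emptyset,(1)]$.
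\end{example}

The definition for generic matrices is simpler.

\begin{definition}\label{def:gen}
Let $R=\Sym(U\otimes U')$. Here every arc of $\nu$ may be flipped, and flipping means exchanging the symbols at its two ends. Let $D'(\nu)$ be the set of partitions obtained by flipping a set of arcs. The set $\cQ(\nu)$ contains one cube for each set $B$ of arcs which are not leaves: $\mu^+$ is obtained from $\nu$ by flipping $B$, and $\mu^-$ by flipping all leaves as well. The characters $\ell_\nu$ are defined by
\[
s_\mu(x)s_\mu(y)\prod_{i,j}(1+x_iy_j)=\sum_{\nu:\ \mu\in D'(\nu)}\ell_\nu .
\]
\end{definition}

The analogue of \eqref{adjacent} for $D'(\nu)$ is clear, since adding a box exchanges the symbols at two adjacent vertices.

\section{The periplectic Lie superalgebra}

In this section $R=\Sym(S^2U)$ and $\dim U=N$. All partitions have at most $N$ rows, and characters are taken in $N$ variables. We allow odd morphisms and ignore parity shifts.

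The periplectic Lie superalgebra is
\[
\mg=\mg_-\oplus\mg_0\oplus\mg_+=S^2U^*\oplus\mathfrak{gl}(U)\oplus\Lambda^2U .
\]
Its natural module is $W=U\oplus U^*$, with $U^*$ odd. Modules are graded by the action of ${\rm id}_U\in\mg_0$, so that $\mg_\pm$ has degree $\pm2$. Let $\cP$ be the category of finite dimensional $\mg$-modules which are polynomial over $\mg_0$.

\begin{definition}
The \emph{Kac module} $K(\la)\in\cP$ is coinduced from the $(\mg_0\oplus\mg_+)$-module $\bS_\la U$, on which $\mg_+$ acts by zero.
\end{definition}

Thus $K(\la)=\bS_\la U\otimes\Lambda(S^2U)$, the algebra $\mg_-$ acts by contraction, and $\ch K(\la)=s_\la P$. By Frobenius reciprocity $\End_\mg K(\la)=\mC$. The socle $L(\la)$ of $K(\la)$ is generated by the part $\bS_\la U$ of lowest degree and is simple. The $L(\la)$ are all the simple objects of $\cP$, and the other composition factors of $K(\la)$ start in higher degree.

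\begin{lemma}\label{lem:linear}
The complex \eqref{Koszul} is a complex in $\cP$, with $R_\mu\otimes\Lambda(R_1)=K(2\mu)$.
\end{lemma}

\begin{proof}
The map $\varphi=\varphi_{\mu,\kappa}$ commutes with $\mg_0$ and, up to sign, with the contractions. Let $\pi\colon K(2\mu)\to\bS_{2\kappa}U$ be $\varphi$ followed by the projection to the lowest degree. The skew shape $2\kappa/2\mu$ is a horizontal domino, so by Pieri's rule $\bS_{2\kappa}U$ does not occur in $\mg_+\otimes\bS_{2\mu}U$. Hence $\pi$ vanishes on $\mg_+K(2\mu)$, and it induces a $\mg$-homomorphism $K(2\mu)\to K(2\kappa)$. This agrees with $\varphi$, because a $(\mg_-\oplus\mg_0)$-homomorphism to $K(2\kappa)$ is determined by its projection to $\bS_{2\kappa}U$.
\end{proof}

By the tensor identity, $K(\la)\otimes W$ is filtered by the Kac modules of the dominant weights $\la\pm\epsilon_i$. In the diagram, these are obtained by moving one of the first $N$ symbols $\bullet$ to an adjacent vertex carrying $\circ$. Up to a shift of the labels, our Kac modules are the thick Kac modules of \cite{BDEA}. We quote the following from Sections 4 and 5 of that paper.

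\begin{theorem}\label{thm:theta}
There is a decomposition $-\otimes W=\bigoplus_{p\in\mZ}\Theta_p$ into exact functors such that $\Theta_pK(\la)$ is filtered by those Kac modules, each occurring once, for which the $\bullet$ has moved to the vertex $p$.
\end{theorem}

For $p\geq-N$ the functor $\Theta_p$ sends each $K(\la)$ into $\cP$. By exactness it preserves $\cP$.

\begin{definition}
For $M\in\cP$ let $F_\emptyset(M)$ be the part of $M$ of degree zero. For $\nu\neq\emptyset$ choose a leaf $(p,p+1)$ of $\nu$ and put $F_\nu=F_{\nu^-}\circ\Theta_p$. Further, for a symmetric power series $g=\sum_\la g_\la s_\la P$ put
\[
f_\nu(g)=\sum_{\la\in D(\nu)}g_\la .
\]
\end{definition}

The functors $F_\nu$ are exact. By \eqref{ell} we have $g=\sum_\nu f_\nu(g)\ell_\nu$ for every $g$.

\begin{proposition}\label{prop:F}
For every $M\in\cP$ and all choices of leaves, $\dim F_\nu(M)=f_\nu(\ch M)$. In particular
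\[
\ch M=\sum_\nu\dim F_\nu(M)\,\ell_\nu .
\]
\end{proposition}

\begin{proof}
For $M=K(\la)$ we have to show that $\dim F_\nu K(\la)$ is $1$ if $\la\in D(\nu)$ and $0$ otherwise. This is clear for $\nu=\emptyset$. It follows by induction from Theorem \ref{thm:theta} and Lemma \ref{lem:recursion}. The bound on the number of rows plays no role, since all elements of $D(\nu^-)$ are contained in $\nu$.

Both sides are additive in $M$. Both vanish if $M$ lives in degrees greater than $|\nu|$, because $\Theta_p$ lowers the lowest degree by at most one. Modulo such modules, the Kac modules span the Grothendieck group of $\cP$.
\end{proof}

\begin{remark}\label{rem:simple}
The decomposition numbers of thick Kac modules in \cite[Section 6]{BDEA} say that $[K(\la):L(\nu)]$ is $1$ for $\la\in D(\nu)$ and $0$ otherwise. Hence $\ell_\nu=\ch L(\nu)$, and Theorem \ref{thmB} lists the composition factors of the linear strands. This identification is not used in the proofs.
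\end{remark}

The next lemma determines the differential.

\begin{lemma}\label{lem:edge}
Let $\mu\subset\kappa$ differ by one box and lie in a cube of $\cQ(\nu)$. Then $F_\nu(\varphi_{\mu,\kappa})$ is an isomorphism of one-dimensional spaces.
\end{lemma}

\begin{proof}
The partition $2\mu$ is obtained from $2\kappa$ by flipping a leaf $(p,p+1)$ of $\nu$. At the vertices $p-1,p,p+1$ the diagram of $2\mu$ reads $\bullet\circ\circ$, and that of $2\kappa$ reads $\circ\circ\bullet$. Let $\la$ have $\circ\bullet\circ$ there and agree with both elsewhere. By Theorem \ref{thm:theta},
\[
\Theta_pK(2\mu)\cong K(\la)\cong\Theta_pK(2\kappa).
\]

The image of $\varphi=\varphi_{\mu,\kappa}$ contains $\bS_{2\kappa}U$. So the image of $\varphi\otimes{\rm id}_W$ contains $\bS_{2\kappa}U\otimes U^*$, which is the whole part of $K(2\kappa)\otimes W$ of degree $|2\kappa|-1=|\la|$. The summand $K(\la)$ is non-zero in this degree. Hence $\Theta_p(\varphi)\neq0$, and it is an isomorphism because $\End_\mg K(\la)=\mC$.

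If $F_\nu$ was defined using the leaf $(p,p+1)$, we are done. But the rank of $F_\nu(\varphi)$ equals $f_\nu(\ch({\rm im}\,\varphi))$ by Proposition \ref{prop:F}, so it does not depend on the choice of leaves.
\end{proof}

\section{The Syzygy Theorem}

\begin{proof}[Proof of Theorem \ref{thmB} for symmetric matrices]
It suffices to prove the formula in $N$ variables for every $N$. Note that $\ell_\nu$ then vanishes if $\nu$ has more than $N$ rows. By Lemma \ref{lem:linear}, Proposition \ref{prop:F} and the exactness of $F_\nu$,
\[
\ch T_k(I)=\sum_\nu\dim H^k\big(F_\nu C(I)\big)\,\ell_\nu .
\]

Consider first $I=0$. The complex $F_\nu C(0)$ is a sum of lines, one for each $\mu$ with $2\mu\in D(\nu)$. By \eqref{adjacent} it is a direct sum of subcomplexes indexed by the cubes $Q=[\mu^-,\mu^+]$ in $\cQ(\nu)$. In each cube all edges are isomorphisms by Lemma \ref{lem:edge}. All squares anticommute, since the differential has square zero.

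Order the boxes of $\mu^+/\mu^-$ and choose a non-zero vector in the line of $\mu^-$. For $F\subseteq\mu^+/\mu^-$, let $u_F$ be its image under the edges which add the boxes of $F$ in increasing order. In the basis $(u_F)$, the summand belonging to $Q$ is the augmented cochain complex of the full simplex on $\mu^+/\mu^-$. The vector $u_F$ has degree $|\mu^-|+|F|$.

For general $I$, the complex $F_\nu C(I)$ is the quotient by those $u_F$ for which $\mu^-\cup F\in\cI$. So the summand belonging to $Q$ becomes the augmented cochain complex of $\Delta_I(Q)$, with the faces of dimension $j$ in degree $|\mu^-|+j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} for generic matrices]
Now let $\mg=\mathfrak{gl}(U|U'^*)$, with $\mg_+=U\otimes U'$ and $\mg_-=\mg_+^*$. Partitions have at most $\min(\dim U,\dim U')$ rows. The space $K(\mu)=R_\mu\otimes\Lambda(R_1)$ is the module coinduced from $R_\mu$, that is a dual Kac module. It has a simple socle $L(\mu)$, which is generated by $R_\mu$. The complex $C(0)$ is the de Rham complex of the purely odd homogeneous superspace with tangent space $\mg_-$, so the $\varphi_{\mu,\kappa}$ are $\mg$-linear; see also \cite{RW2}.

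We use two standard facts from \cite{Brundan} and \cite{BS}. To compare with the weight diagrams there, take $\mg_-$ as the positive odd part and reflect the number line.
\begin{enumerate}[(i)]
\item The composition factors of $K(\mu)$ are the $L(\nu)$ with $\mu\in D'(\nu)$, each occurring once. In particular $\ell_\nu=\ch L(\nu)$.
\item Let $\kappa$ be obtained from $\mu$ by moving a $\bullet$ from $p$ to $p+1$. There is an exact translation functor $\Theta$ such that $\Theta K(\mu)\cong\Theta K(\kappa)$ is a dual Kac module, and $\Theta L(\nu)\neq0$ if and only if $(p,p+1)$ is a leaf of $\nu$.
\end{enumerate}

The image of $\varphi_{\mu,\kappa}$ contains $L(\kappa)$, which is not killed by $\Theta$. So $\Theta(\varphi_{\mu,\kappa})$ is a non-zero endomorphism of a dual Kac module, hence an isomorphism. Consequently no $L(\nu)$ with the leaf $(p,p+1)$ occurs in the kernel of $\varphi_{\mu,\kappa}$.

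This is Lemma \ref{lem:edge} for the exact functor $F_\nu=\Hom_\mg(P(\nu),-)$, where $P(\nu)$ is the projective cover of $L(\nu)$. The rest of the previous proof applies without change.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Put $\gamma_r(\mu)=\sum_{i\geq r}\mu_i$. By \cite{DEP} and \cite{Ab}, the set $\cI$ is defined by inequalities of the form $\gamma_r(\mu)\geq a_r$. So it is closed under moving a box to a lower row.

Let $\Delta=\Delta_I(Q)$ and $z=z_Q$. The faces $F$ with $F\cup\{z\}\in\Delta$ form a subcomplex $\Gamma$, which is a cone or empty. Hence $\widetilde H^*(\Delta)=H^*(\Delta,\Gamma)$. Let $F\in\Delta\setminus\Gamma$ and $z'\in F$. Replacing $z'$ by $z$ moves a box upwards, so the result is again in $\Delta$. This means $F\setminus\{z'\}\in\Gamma$. Therefore the relative cochain complex has zero differential. Its basis $\Delta\setminus\Gamma$ corresponds, via $\mu=\mu^-\cup F$, to the partitions in the statement.

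For Pfaffians the inequalities of \cite{AD} concern the columns of $\mu$, and the same argument applies with the directions reversed.
\end{proof}

\begin{example}
The $a$th symbolic power of the ideal of $r\times r$ minors has $\cI=\{\mu\mid\gamma_r(\mu)\geq a\}$. A cube with $t\geq1$ boxes contributes only if all of them lie in rows $\geq r$. With $j=a-1-\gamma_r(\mu^-)$, it then contributes $\binom{t-1}{j}\ell_\nu$ to the strand $|\mu^-|+j$.
\end{example}

\begin{remark}
Let $\Delta$ be any simplicial complex on the set of removable boxes of a partition $\mu^+$, and let $\mu^-$ be $\mu^+$ with all these boxes removed. The cube $Q=[\mu^-,\mu^+]$ belongs to $\cQ(2\mu^+)$ in the symmetric case, and to $\cQ(\mu^+)$ in the generic case. If $I$ is generated by the $R_{\mu^-\cup F}$ with $F\notin\Delta$, then $\Delta_I(Q)=\Delta$. So the simplicial cohomology in Theorem \ref{thmB} cannot be avoided.
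\end{remark}

\section{The ortho-symplectic supergroup}

We return to $R=\Sym(S^2U)$. For Theorem \ref{thmA} we need the characters attached to rectangles.

\begin{lemma}\label{lem:rectangle}
If $1\leq b\leq a$, then $\ell_{(a^b)}=L_{a,b}(1)$.
\end{lemma}

\begin{proof}
Work with $N\geq b$ variables and write $E=L_{a,b}(1)$. We must show that $f_\kappa(E)$ is $1$ for $\kappa=(a^b)$ and $0$ for all other $\kappa$.

Identify $s_\la P$ with $v_{\la_1-1}\wedge\dots\wedge v_{\la_N-N}$ in the completed exterior algebra on vectors $v_p$, $p\in\mZ$. Let $\theta_p$ be the derivation which sends $v_{p-1}$ and $v_{p+1}$ to $v_p$, and the other basis vectors to zero. Lemma \ref{lem:recursion} says that
\begin{equation}\label{ftheta}
f_\kappa=f_{\kappa^-}\circ\theta_p\qquad\text{for every leaf $(p,p+1)$ of $\kappa$.}
\end{equation}
Define
\[
\omega_k(c)=\sum_{\mu}(-1)^{|\mu|}\,v_{c+2\mu_1-1}\wedge\dots\wedge v_{c+2\mu_k-k},
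\]
where $\mu$ has at most $k$ rows. A partition with exactly one odd part arises from two even partitions, by adding or by removing a box, and these occur with opposite signs. Hence
\begin{equation}\label{killed}
\theta_p\,\omega_k(c)=0\qquad\text{for }p\neq c-k-1 .
\end{equation}

Split the variables into $y=(y_1,\dots,y_b)$ and $z=(z_1,\dots,z_{N-b})$. Consider the operator
\[
g\longmapsto\sum_{\sigma\in S_N/(S_b\times S_{N-b})}\sigma\Big(g\prod_{i,j}\frac{y_i}{y_i-z_j}\Big).
\]
It is linear over symmetric functions, and it sends $s_\alpha(y)s_\beta(z)$ to the quotient of alternants $s_{(\alpha,\beta)}$. By the dual Cauchy identity it sends $(y_1\cdots y_b)^a\prod(1+y_iz_j)$ to $E$. Here we use $b\leq a$, which makes all the sequences $(a^b+\alpha,\alpha')$ partitions. Now $P=P(y)P(z)\prod(1+y_iz_j)$, and $P(y)^{-1}=\sum_\mu(-1)^{|\mu|}s_{2\mu}(y)$. Dividing by $P$, we obtain
\[
E=\omega_b(a)\wedge\omega_{N-b}(-b).
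\]

Remove the boxes of $\kappa$ one at a time, in any order, and apply \eqref{ftheta}. Only operators $\theta_p$ with $p\geq-N$ occur. By \eqref{killed} they kill the second factor of $E$, so they act on the first factor alone. Again by \eqref{killed}, the result is zero if the first box removed has content different from $a-b$. Thus $f_\kappa(E)=0$ unless $\kappa$ is empty or is a rectangle $((a+j)^{b+j})$.

Since $E$ begins with $s_{(a^b)}$, we get $0$ for the empty partition and for $j<0$, and we get $1$ for $j=0$. Let $j>0$. Remove the boxes along antidiagonals, starting from the corner. The $(b+1)$th antidiagonal has $b+1$ boxes, and it contributes a product $\theta_p\theta_{p+2}\cdots\theta_{p+2b}$. Every wedge in the image of this product contains all of $v_p,v_{p+2},\dots,v_{p+2b}$. So it kills all wedges of $b$ vectors, and $f_\kappa(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
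By Theorem \ref{thm:SFT}, $A=R/I$, where $\cI$ consists of the partitions containing the box $z=(m+1,n+1)$. If $z\in\mu^-$, then $\Delta_I(Q)$ is empty. Otherwise it is the full simplex on the boxes of $\mu^+/\mu^-$ different from $z$. So $Q\in\cQ(\nu)$ contributes only if $\nu=\emptyset$ or $\mu^+/\mu^-=\{z\}$. The first case gives the summand $1$. In the second case $Q$ contributes $\ell_\nu$ once, to the strand $|\mu^-|$, and $\nu$ has a single leaf. Hence $\nu$ is a rectangle $(a^b)$.

The diagram of $(a^b)$ has $a$ symbols $\circ$ followed by $b$ symbols $\bullet$. Its arcs $c_1,\dots,c_{\min(a,b)}$ are nested, with $|c_i|=i$. Conditions (A1)--(A3) hold in exactly two cases:
\begin{itemize}
\item $a$ is even. Then $S_0=\emptyset$, and we put $\eta=0$.
\item $a$ is odd, $b$ is even and $a>b$. Then $S_0=\{c_b\}$, and we put $\eta=1$.
\end{itemize}
The cubes correspond to the subsets $B\subseteq\{1,\dots,J\}$, where $J=\lfloor(\min(a,b)-1)/2\rfloor$ and $j\in B$ stands for the arc $c_{2j+1}$. Flipping $c_{2j+1}$ moves two $\bullet$'s across the leaf and removes $2(4j+1)$ boxes. Selecting $c_b$ moves one $\bullet$ across the leaf and removes $2b$ boxes.

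Put $q=|B|$. The $\bullet$ of the leaf belongs to row $b-2q-\eta$ of $2\mu^+$, and this row has length $a-2q-\eta$. So $\mu^+/\mu^-=\{z\}$ means
\[
a=2n+2q+2+\eta,\qquad b=m+2q+1+\eta .
\]
The case $\eta=1$ occurs exactly if $m$ is even and $m\leq2n$. In both cases $J=q+e$.

The lowest term $s_\nu$ of $\ell_\nu$ lies in homological degree
\[
\tfrac12|\nu|-|\mu^-|=1+\eta b+\sum_{j\in B}(4j+1),
\]
and the terms of degree $|\nu|+2i$ lie $i$ steps further. Summing over the subsets $B$ of size $q$ gives
\[
\sum_Bw^{1+\sum_{j\in B}(4j+1)}=w^{(q+1)(2q+1)}\genfrac{[}{]}{0pt}{}{q+e}{q}_{w^4}.
\]
This proves the theorem, provided that $\ell_{(a^b)}=L_{a,b}(1)$ for all rectangles which occur.

For $b\leq a$ this is Lemma \ref{lem:rectangle}. If $b>a$, then $a=2u$ is even. Apply the computation just made to $\OSp(r|0)$ with $r=b-a+1$, that is to the ideal of minors of size $r+1$. It shows that the strand $ur$ has character $\ell_{(a^b)}$. By \cite{JPW}, see also \cite[Theorem 6.3.1]{Weyman}, this strand is the multiplicity free sum of the Schur functors with Frobenius coordinates $(p_1,\dots,p_{2u}\,|\,p_1+r-1,\dots,p_{2u}+r-1)$. These are exactly the partitions $(a^b+\alpha,\alpha')$ for which $\alpha$ has at most $a$ rows.
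\end{proof}

\begin{example}
Let $G=\OSp(2|2)$ and $\dim U=4$. Only $q=0$ contributes. The groups $\Tor_1,\dots,\Tor_5$ are the Schur modules for
\[
(4,4,4),\quad(5,4,4,1),\quad(5,5,4,2),\quad(5,5,5,3),\quad(5,5,5,5),
\]
of dimensions $35,70,45,10,1$. The last one comes from the term with $\varepsilon$. Since the ideal has codimension three, the algebra of invariants is not Cohen-Macaulay, in contrast to the classical cases.
\end{example}

\begin{remark}
Passing to multilinear parts turns Theorem \ref{thmA} into a resolution of $\End_G(V^{\otimes d})$ by $S_{2d}$-modules, which begins with \eqref{SW}. A constituent $s_\kappa$ of $\Tor_i$ with $|\kappa|=2j$ contributes to the $i$th term the module induced from $S^\kappa\boxtimes\Br_{d-j}(\delta)$, where $S^\kappa$ is the Specht module. In particular all relations among the relations are generated by the single Specht module for $(2n+3,(2n+2)^m,1)$.
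\end{remark}

\begin{remark}
We have determined the terms of the minimal resolutions, but we have not written down their differentials. Also, Theorem \ref{thmA} concerns the supergroup. The Lie superalgebra $\mathfrak{osp}(V)$ has further invariants, the super Pfaffians, see \cite{Sergeev} and \cite{LZ3}. Their syzygies are not treated here.
\end{remark}

\end{document}
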